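\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cay}{Cay}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\renewcommand{\epsilon}{\varepsilon}

\title[The uniqueness threshold and the first $\ell^2$-Betti number]{On the uniqueness threshold and the first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finitely generated one-ended groups all of whose Cayley graphs have uniqueness threshold $p_u=1$ for Bernoulli percolation. This answers a question of Benjamini and Schramm. The first $\ell^2$-Betti number of these groups can be any prescribed non-negative real number, including zero.

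In the opposite direction, we show that cycles of the kind which bound the first $\ell^2$-Betti number of a group of prime exponent also force $p_u<1$.
\end{abstract}

\maketitle

Cycles in a Cayley graph make the first $\ell^2$-Betti number small. Feldkamp and Kionke \cite{FK} turned this observation of Pichot \cite{Pichot} into a method. Using the cycles $(ab)^q$ in groups of prime exponent $q$, they proved that $b_1^{(2)}$ vanishes for free Burnside groups of large prime exponent. Donoso-Echenique and Silva \cite{DS} have since shown that free Burnside groups of large odd exponent have cost $1$.

Percolation asks more of the cycles: some of them should survive the random deletion of edges. Keep each edge of $\Cay(G,S)$ independently with probability $p$. The \emph{uniqueness threshold} $p_u$ is the infimum of those $p$ for which there is almost surely exactly one infinite cluster. It provides another upper bound that depends only on the Cayley graph, namely $b_1^{(2)}(G)\le |S|\,(p_u-p_c)$, where $p_c$ is the threshold for the existence of an infinite cluster; see \cite{Gab05}.

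If $G$ has more than one end, then $p_u=1$. In 1996 Benjamini and Schramm \cite[Question~3]{BS} asked whether $p_u<1$ holds for every transitive graph with one end; see also \cite[Chapter~7]{LP}. The answer is positive for finitely presented groups \cite{BB}, for Kazhdan groups and certain wreath products \cite{LS}, and for amenable groups \cite{DGRSY}. To our knowledge the general question has remained open. We answer it in the negative, and we show that no value of the first $\ell^2$-Betti number restores a positive answer.

\begin{theorem}\label{thm:main}
Let $\beta\ge 0$ be a real number. There is a finitely generated, residually finite, one-ended group $G$ such that
\begin{enumerate}[ (a)]
\item $p_u(\Cay(G,S))=1$ for every finite generating set $S$;
\item $b_1^{(2)}(G)=\beta$, and every essentially free probability measure preserving action of $G$ has cost $1+\beta$.
\end{enumerate}
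\end{theorem}

\begin{corollary}
There is a one-ended Cayley graph with $p_u=1$. The group can be chosen to have vanishing first $\ell^2$-Betti number and fixed price one.
\end{corollary}

On the other hand, the cycles provided by a prime exponent do survive.

\begin{theorem}\label{thm:prime}
Let $q$ be a prime and let $G$ be an infinite finitely generated group of exponent $q$. Then $p_u(\Cay(G,S))<1$ for every finite generating set $S$.
\end{theorem}

\medskip

The groups in Theorem \ref{thm:main} are limits of trees of finite $2$-groups whose edge groups grow. Limits of this kind go back to Dunwoody \cite{Dun93,Dun98}; see also Bestvina--Feighn \cite{BF} and Minasyan \cite{Min}. Controlling $b_1^{(2)}$ along a sequence of quotients by Pichot's semicontinuity is an idea used by L\"uck and Osin \cite{LO}. What we add is a comparison of percolation before and after a fold (Lemma \ref{lem:main}). It lets us remove every finite cut, and as much of the first $\ell^2$-Betti number as we wish, while distant points remain unlikely to be connected.

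\medskip

Section \ref{sec:perc} introduces folds and proves the comparison. Section \ref{sec:torsion} treats groups of prime exponent. In Section \ref{sec:folding} we construct the groups of Theorem \ref{thm:main}.

\section{Percolation and the Cayley graph}\label{sec:perc}

Let $G$ be a group and let $S$ be a finite family of generators. The graph $\Cay(G,S)$ has vertex set $G$, and for each $h\in G$ and $s\in S$ it has an edge $(h,s)$ joining $h$ to $hs$. We keep loops and parallel edges. In \emph{$p$-percolation} every edge is open with probability $p$, independently of the others. The \emph{clusters} are the components of the open subgraph. We write $\tau^G_p(x,y)$ for the probability that $x$ and $y$ lie in the same cluster. This number is increasing in $p$ and invariant under left translation.

If $G$ is infinite, then
\begin{equation}\label{eq:criterion}
\text{a.s.\ there is a unique infinite cluster}\iff \inf_{g\in G}\tau_p^G(1,g)>0 .
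\end{equation}
The implication from left to right follows from the Harris inequality. The converse is \cite[Theorem~4.1]{LS}.

We need the following standard coupling.

\begin{lemma}\label{lem:links}
Let $(F_i)_{i\in I}$ be connected subgraphs of a graph. Assume that each has at most $M$ edges and that each edge lies in at most $M$ of them. Add to $p$-percolation independent \emph{links}, where the $i$-th link is present with probability $\delta$ and joins all vertices of $F_i$. The resulting model can be coupled with $p'$-percolation, for
\[
p'=1-(1-p)(1-\delta^{1/M})^M,
\]
in such a way that each of its clusters is contained in a $p'$-cluster.
\end{lemma}
\begin{proof}
Mark each pair $(a,i)$, where $a$ is an edge of $F_i$, independently with probability $\delta^{1/M}$. The events that all pairs with second entry $i$ are marked are independent and have probability at least $\delta$. So we may assume that the $i$-th link is present only if the $i$-th event occurs. Declare $a$ open in the second model if it is open in the $p$-percolation or occurs in a marked pair. This happens independently for different edges, with probability at most $p'$.
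\end{proof}

\begin{remark}\label{rem:generators}
Take $p=0$, and let the $F_i$ be paths in one Cayley graph that represent the edges of another. Then Lemma \ref{lem:links} and \eqref{eq:criterion} recover the known fact that the property $p_u<1$ does not depend on the generating set. For the same reason it does not depend on our convention about loops and parallel edges.
\end{remark}

We refer to \cite{Serre} for trees of groups.

\begin{definition}
A finite tree of groups $\cT$ with fundamental group $H$ is \emph{admissible} if its vertex groups are finite $2$-groups and $H$ has a free normal subgroup whose index is a power of $2$. Let $\mathcal N(H)$ be the set of all such subgroups. A statement holds \emph{for all deep $N$} if it holds for every $N\in\mathcal N(H)$ contained in some fixed member of $\mathcal N(H)$.
\end{definition}

The set $\mathcal N(H)$ is closed under finite intersections. Its total intersection is trivial, since a free group of finite rank has characteristic subgroups of $2$-power index with trivial intersection. Hence, for all deep $N$, the map $H\to H/N$ is injective on a given finite set.

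We denote the vertex and edge groups by $H_v$ and $H_e$. The Euler characteristic of $H$ is
\[
\chi(H)=\sum_v\frac1{|H_v|}-\sum_e\frac1{|H_e|}.
\]
If $\chi(H)<0$, then $H$ is infinite and virtually free, and $b_1^{(2)}(H)=-\chi(H)$.

Let $\cT$ be admissible. Consider an edge with group $C$ whose endpoints have groups $X$ and $Y$. Suppose that we are given subgroups
\[
C\subsetneq X'\le X,\qquad C\subsetneq Y'\le Y .
\]
Put $L=\langle X',Y'\rangle\cong X'*_CY'$. Replacing the edge $X*_CY$ by the two edges
\[
X*_{X'}L*_{Y'}Y
\]
gives a tree of groups $\cT'$ with the same fundamental group $H$.

\begin{definition}
Let $N\in\mathcal N(H)$ and put $D=L/(L\cap N)$. The \emph{fold} of $\cT$ along $(X',Y')$ with respect to $N$ is the tree of groups $\bar\cT$ obtained from $\cT'$ by replacing $L$ with $D$. Its fundamental group is $\bar H=H/\langle\!\langle L\cap N\rangle\!\rangle$.
\end{definition}

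The finite groups $X'$ and $Y'$ embed in $D$, because $N$ is torsion-free. The natural map $\bar H\to H/N$ is injective on every vertex group of $\bar\cT$. So $D$ is a $2$-group, the kernel of this map is free, and $\bar\cT$ is admissible. We identify the vertex groups of $\cT$ with their images in $\bar H$. Note that
\begin{equation}\label{eq:euler}
\chi(\bar H)=\chi(H)+\frac1{|C|}-\frac1{|X'|}-\frac1{|Y'|}+\frac1{|D|},
\end{equation}
and that $|D|$ exceeds any given bound for all deep $N$.

Let $S$ be a finite generating family of $H$ such that each $s\in S$ lies in the group of some vertex $v(s)$ of $\cT$. We use the same family for $\bar H$. We now describe how percolation decomposes along $\cT'$. The description applies verbatim to $\bar\cT$.

The vertices of the Bass--Serre tree $T$ of $\cT'$ are the cosets of the vertex groups, which we call \emph{bags}. The edges of $T$ are the cosets of the edge groups. Assign the edge $(h,s)$ of the Cayley graph to the bag $hH_{v(s)}$, which contains both of its endpoints. No edge is assigned to a coset of $L$.

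Let $\be$ be an oriented edge of $T$. Its \emph{branch} consists of the edges of the Cayley graph that are assigned to bags in the half-tree to which $\be$ points. The bags that contain a given $h\in H$ span a translate of $\cT'$ in $T$, and the edges of this subtree are cosets that contain $h$. Consequently, an element that lies in bags on both sides of $\be$ belongs to the coset $\be$. In other words, a path can enter or leave the branch only through $\be$.

Let $P_\be$ be the partition of the finite set $\be$ given by connectivity through open edges of the branch. If $\be$ points to the bag $B$, then the previous paragraph gives the following recursion.
\begin{enumerate}
\item[(R)] The partition $P_\be$ is the restriction to $\be$ of the equivalence relation on $B$ generated by the open edges assigned to $B$ and the partitions $P_\bff$. Here $\bff$ ranges over the edges of $T$ that leave $B$, except the reverse of $\be$.
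\end{enumerate}
The inputs in (R) are independent. If we use all edges $\bff$ that leave $B$, then the equivalence relation generated is the restriction of the cluster relation to $B$.

The following comparison is the basis of the construction.

\begin{lemma}\label{lem:main}
Let $0<p<p'<1$. Assume that almost surely every cluster of $p'$-percolation on $\Cay(H,S)$ meets $L$ in a finite set. Then for all deep $N$ we have
\[
\tau_p^{\bar H}(x,y)\le\tau^H_{p'}(x,y)
\]
whenever $x$ and $y$ lie in the same vertex group of $\cT$.
\end{lemma}
\begin{proof}
The trees $\cT'$ and $\bar\cT$ have the same oriented edges and the same edge groups. We consider families $\mu=(\mu_e)$ indexed by these oriented edges, where $\mu_e$ is an $H_e$-invariant probability measure on the set of partitions of $H_e$. By translation, $\mu_e$ defines a random partition of each coset of type $e$.

Let $\Phi(\mu)$ be the family of laws produced by (R) for $\cT'$ when the edges are open with probability $p$ and the partitions $P_\bff$ are independent with laws $\mu$. Define $\bar\Phi(\mu)$ in the same way using $\bar\cT$. We order partitions by coarsening and write $\preceq$ for stochastic domination. Both maps are monotone. Moreover $\bar\Phi(\mu)_e=\Phi(\mu)_e$, unless $e$ points to the new vertex.

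Let $\bar\mu$ be the family of laws of the partitions $P_\be$ for $p$-percolation on $\Cay(\bar H,S)$. Let $\mu^0$ be the family concentrated on the partitions into singletons. Then $\bar\Phi^r(\mu^0)$ describes connectivity through the edges assigned to the first $r$ layers of bags of a branch. Since paths are finite,
\begin{equation}\label{eq:least}
\bar\mu=\lim_{r\to\infty}\bar\Phi^r(\mu^0).
\end{equation}

Next we define an \emph{enhanced model} on $H$. To $p$-percolation we add, independently for each unoriented edge of $T$ and with probability $\delta$, a link that joins all elements of the corresponding coset. Each edge group is contained in a finite connected subgraph of $\Cay(H,S)$, and we use one translate of this subgraph for each coset. Lemma \ref{lem:links} then shows that for small $\delta>0$ the enhanced model is dominated by $p'$-percolation. Fix such a $\delta$. It does not depend on $N$.

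For $\be$ of type $e$, let $\nu_e$ be the law of the partition of $\be$ given by the open edges of its branch, the link of $\be$, and the links of all edges of $T$ beyond $\be$. Then
\begin{equation}\label{eq:fixed}
\nu_e=(1-\delta)\,\Phi(\nu)_e+\delta\,\omega_e ,
\end{equation}
where $\omega_e$ is the point mass at the partition with one class.

Let $e$ point to the new vertex. We claim that $\bar\Phi(\nu)_e$ is arbitrarily close to $\Phi(\nu)_e$ in total variation for all deep $N$. Put independent partitions with laws $\nu$ on the cosets of $X'$ and $Y'$ in $L$. They generate the restriction to $L$ of the cluster relation of the enhanced model. By assumption its classes are almost surely finite. This remains true if we omit the partition on the coset $H_e$, as (R) prescribes.

Given $\epsilon>0$, we can therefore choose a finite set $F\subseteq L$ that contains the classes of all elements of $H_e$ with probability at least $1-\epsilon$. For all deep $N$, the projection $L\to D$ is injective on $FX'\cup FY'$. It then gives a bijection between the cosets of $X'$ and $Y'$ in $L$ that meet $F$ and those in $D$ that meet the image of $F$. Use the same partitions on corresponding cosets. If the classes of the elements of $H_e$ lie in $F$, then their images are exactly the classes of these elements in $D$. So the two partitions of $H_e$ agree with probability at least $1-\epsilon$. This proves the claim.

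Now let $e$ be arbitrary, and let $U$ be a non-empty increasing set of partitions of $H_e$. By \eqref{eq:fixed}, either $\nu_e(U)=1$ or $\nu_e(U)>\Phi(\nu)_e(U)$. There are only finitely many pairs $(e,U)$. Hence the claim implies that
\[
\bar\Phi(\nu)\preceq\nu
\]
for all deep $N$. By monotonicity $\bar\Phi^r(\mu^0)\preceq\nu$ for all $r$, and \eqref{eq:least} gives $\bar\mu\preceq\nu$.

Finally, let $x,y\in H_v$ for a vertex $v$ of $\cT$. The event that $x$ and $y$ are connected is an increasing function of the states of the edges assigned to the bag $H_v$ and of the partitions attached to the edges that leave this bag. The function is the same for $H$ and $\bar H$. With input laws $\bar\mu$ the event has probability $\tau_p^{\bar H}(x,y)$. With input laws $\nu$ its probability is the connection probability in the enhanced model, which is at most $\tau^H_{p'}(x,y)$.
\end{proof}

\section{Groups of prime exponent}\label{sec:torsion}

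An infinite finitely generated torsion group is not virtually cyclic, so it has superlinear growth. By \cite{DGRSY} its Cayley graphs satisfy $p_c<1$. If the group is amenable, then $p_u=p_c$; see \cite[Chapter~7]{LP}. Theorem \ref{thm:prime} therefore follows from the next result.

The proof chooses the word $b$ in the cycle $(bg)^q$ at random. It then applies the second moment method for random paths, as in \cite{BPP}.

\begin{theorem}\label{thm:prime-bound}
Let $q$ be a prime and let $G$ be a non-amenable group of exponent $q$ with a finite generating set $S$. Let $\rho<1$ be the spectral radius of the simple random walk on $\Cay(G,S)$. Then
\[
p_u(\Cay(G,S))\le\rho^{1/(8q)} .
\]
\end{theorem}
\begin{proof}
A uniformly random word of length $i$ in the letters $s^{\pm1}$ represents any given element with probability at most $\rho^i$.

Let $g\ne1$ be given by a word of length $r$, and let $b$ be a uniformly random word of the same length. Put $x=bg$. Since $x^q=1$, the word $(bg)^{q-1}b$ spells a path $\gamma$ from $1$ to $g^{-1}$. Its length is $m=(2q-1)r$. Denote its vertices by $v_0,\dots,v_m$ and put $\bar t=\min(t,m-t)$, so that $\bar t\le qr$. We claim that
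\begin{equation}\label{eq:spread}
\bbP(v_t=y)\le\rho^{\bar t/(2q)}\qquad\text{for all $t$ and all $y\in G$}.
\end{equation}
We use that the $j$-th power map of $G$ is injective for $1\le j\le q-1$.

Suppose that $v_t$ lies on a segment spelled by $g$. Then $v_t=x^jg_2^{-1}$, where $g_2$ is a suffix of $g$ and $1\le j\le q-1$. This determines the element represented by $b$, so the probability in \eqref{eq:spread} is at most $\rho^r$.

Otherwise there is a factorization $b=b_1b_2$, with $b_1$ of length $i$, and there is $0\le j\le q-1$ such that
\[
v_t=x^jb_1=x^{j+1}(b_2g)^{-1}.
\]
If $j\ge1$, then $v_t$ and $b_1$ determine the element $b_2$, which gives the bound $\rho^{r-i}$. If $j\le q-2$, then $v_t$ and $b_2$ determine the element $b_1$, which gives the bound $\rho^i$. For $j=0$ we have $i=t$, and for $j=q-1$ we have $r-i=m-t$. For all other $j$ both bounds apply, and one of them is at most $\rho^{r/2}$. This proves \eqref{eq:spread}.

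Let $\gamma'$ be an independent copy of $\gamma$, with vertices $v'_u$. Let $I$ be the number of edges common to $\gamma$ and $\gamma'$. With $\lambda=\rho^{1/(4q)}$, inequality \eqref{eq:spread} gives
\[
\bbP(v_t=v'_u)\le\min(\lambda^{2\bar t},\lambda^{2\bar u})\le\lambda^{\bar t+\bar u}.
\]
If $I>2k$, then $v_t=v'_u$ for some $u$ and some $t$ with $\bar t\ge k$. Hence $\bbP(I>2k)\le4\lambda^k/(1-\lambda)^2$. For $p^2>\lambda$ we obtain
\[
\bbE\,p^{-I}\le1+\sum_{k\ge0}p^{-2k-2}\,\frac{4\lambda^k}{(1-\lambda)^2}=:K<\infty ,
\]
and $K$ does not depend on $g$.

Let $|\gamma|$ be the number of distinct edges of $\gamma$. Let $Z$ be the average over $\gamma$ of $p^{-|\gamma|}\mathbf 1_{\{\gamma\text{ is open}\}}$. With respect to the percolation, $Z$ has mean $1$ and second moment $\bbE\,p^{-I}$. By the Cauchy--Schwarz inequality,
\[
\tau^G_p(1,g^{-1})\ge\bbP(Z>0)\ge1/K .
\]
The assertion follows from \eqref{eq:criterion}.
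\end{proof}

\section{Folding and one-ended groups}\label{sec:folding}

We keep the notation of Section \ref{sec:perc} and use two kinds of folds. The first kind enlarges an edge group, hardly changes the Euler characteristic, and produces points that are unlikely to be connected.

\begin{lemma}\label{lem:dihedral}
Assume that $[X':C]=[Y':C]=2$.
\begin{enumerate}[ (a)]
\item The hypothesis of Lemma \ref{lem:main} holds for every $p'<1$.
\item Let $p<1$ and $\epsilon>0$. For all deep $N$ there is a subgroup $D'$ with $X'\le D'\le D$ and $[D':X']=4$ such that
\[
\tau^{\bar H}_p(x,y)<\epsilon\qquad\text{for all $x,y\in D'$ with $xX'\ne yX'$}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The subgroup $C$ is normal in $L$, and $L/C$ is infinite dihedral. Call two cosets of $C$ adjacent if they lie in a common coset of $X'$ or of $Y'$. This makes $L/C$ a bi-infinite line. It makes $D/C$ a cycle of length $2m$, where $m$ is a power of $2$ that is arbitrarily large for all deep $N$.

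No edges are assigned to the bags $L$ and $D$. So an open path between two elements of one of these bags is a concatenation of excursions into branches, and each excursion joins two elements of one coset of $X'$ or $Y'$. The path therefore visits all cosets of $C$ along an arc of the line, respectively of the cycle, between its endpoints.

Call a coset of $C$ \emph{blocked} if all edges at its elements are closed. There are at most $w=2|S||C|$ such edges. Thus in $p$-percolation a coset is blocked with probability at least $(1-p)^w$. Each coset shares edges with at most $w$ others. So among any $r$ cosets there are at least $r/(w+1)$ which are blocked independently.

(a): Almost surely there are blocked cosets arbitrarily far out in both directions of the line. A cluster cannot cross any of them.

(b): We may assume that $m\ge8$. The group $D/C$ is dihedral of order $2m$, and $X'/C$ is generated by a reflection. Let $D'/C$ be generated by this reflection and a rotation of order $4$. Then $[D':X']=4$. The four cosets of $X'$ in $D'$ are equally spaced on the cycle, so any arc between two of them has at least $m/2-2$ cosets of $C$ in its interior. For $x,y$ as in the statement, one of the two arcs between $xC$ and $yC$ must have no blocked coset in its interior if $x$ and $y$ are connected. Hence
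\[
\tau_p^{\bar H}(x,y)\le2\bigl(1-(1-p)^w\bigr)^{(m/2-2)/(w+1)} .
\]
The right hand side is smaller than $\epsilon$ for large $m$.
\end{proof}

The second kind of fold lowers the first $\ell^2$-Betti number by a definite amount.

\begin{lemma}\label{lem:branching}
Assume that $[X':C]=2$ and $[Y':C]=4$. Let $p'<1$ and assume that
\[
\tau^H_{p'}(x,y)<\frac1{3|Y'|^2}\qquad\text{for all $x,y\in Y'$ with $xC\ne yC$}.
\]
Then the hypothesis of Lemma \ref{lem:main} holds for $p'$.
\end{lemma}
\begin{proof}
The cluster relation on $L$ is generated by the independent partitions $P_\bff$ of the cosets of $X'$ and $Y'$. These cosets are the vertices of the Bass--Serre tree of $L=X'*_CY'$. They have degrees $2$ and $4$ respectively, and the edges of this tree are the cosets of $C$.

Call a coset of $Y'$ \emph{passable} if its partition joins two elements from different cosets of $C$. These events are independent. By assumption their common probability $\theta$ is less than $1/3$.

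Suppose that the cluster of $h\in L$ meets $L$ in an infinite set. The cosets of $C$ in $L$ that it meets form an infinite subtree. So there is a ray that starts with the edge $hC$ and all of whose interior vertices of degree $4$ are passable. For the first $r$ such vertices there are at most $2\cdot3^r$ possibilities. The probability that such a ray exists is therefore at most $2(3\theta)^r$ for every $r$, and so it is zero.
\end{proof}

An edge of a tree of groups is \emph{degenerate} if its group equals the group of one of its endpoints. Contracting such an edge absorbs one vertex group into another. It changes neither the fundamental group nor the remaining edge groups. A tree without degenerate edges is \emph{reduced}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose an integer $d>2\beta+2$. Let $\cT_0$ be a path with $d$ vertex groups of order $2$ and trivial edge groups. Let $G_0$ be its fundamental group and let $S$ consist of the $d$ involutions. The kernel of $G_0\to(\bbZ/2)^d$ is free, so $\cT_0$ is admissible. Moreover $-\chi(G_0)=d/2-1>\beta$.

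\medskip
\noindent\emph{The sequence of quotients.}
Using folds and contractions, we construct reduced admissible trees $\cT_k$ with fundamental groups $G_k$, and elements $g_1,g_2,\dots$, with the following properties.
\begin{enumerate}[ (i)]
\item $-\chi(G_k)>\beta$.
\item For every $1\le j\le k$, the element $g_j$ lies in a vertex group of $\cT_k$, and there is $p\in(1-1/j,1)$ with $\tau_p^{G_k}(1,g_j)<1/j$.
\end{enumerate}
We use the same name for an element and its images in later quotients. Every vertex group embeds in a vertex group of the next tree. In particular, each element of $S$ always lies in a vertex group.

Suppose that $\cT_k$ has been constructed. By (i) it has an edge. Choose an edge whose group $C$ has the smallest order $c_k$, and let $X$ and $Y$ be the groups of its endpoints. These are $2$-groups that contain $C$ properly. So there are subgroups $X'\le X$ and $Y'\le Y$ that contain $C$ with index $2$.

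For each $j\le k$, choose $p_j>1-1/j$ strictly smaller than the parameter in (ii). Choose $p^*<1$ larger than all these $p_j$ and larger than $1-1/(k+1)$. Fold along $(X',Y')$, and call the resulting group $H_k$. By \eqref{eq:euler}, Lemma \ref{lem:main} and Lemma \ref{lem:dihedral}, the following statements hold for all deep $N$.
\begin{itemize}
\item $-\chi(H_k)=-\chi(G_k)-1/|D|>\beta$.
\item $\tau^{H_k}_{p_j}(1,g_j)<1/j$ for all $j\le k$.
\item There is $X'\le D'\le D$ with $[D':X']=4$ such that, for all $x,y\in D'$ with $xX'\ne yX'$,
\begin{equation}\label{eq:sparse}
\tau_{p^*}^{H_k}(x,y)<\min\Bigl(\frac1{k+1},\ \frac1{3(8c_k)^2}\Bigr).
\end{equation}
\end{itemize}
Fix such an $N$ and choose $g_{k+1}\in D'\setminus X'$. Then $H_k$ satisfies (i) and (ii) for the index $k+1$, with all parameters at most $p^*$.

We perform a second fold if and only if
\begin{equation}\label{eq:second}
X'\ne X\qquad\text{and}\qquad-\chi(H_k)-\frac1{8c_k}>\beta .
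\end{equation}
In this case choose $X''\le X$ containing $X'$ with index $2$, and fold the edge $X*_{X'}D$ along $(X'',D')$. Since $|D'|=8c_k$, inequality \eqref{eq:sparse} shows that Lemma \ref{lem:branching} applies for all $p'\le p^*$. By Lemma \ref{lem:main}, property (ii) is preserved for all deep $N$, with slightly smaller parameters. By \eqref{eq:euler}, the fold lowers $-\chi$ by
\[
\frac1{2c_k}-\frac1{4c_k}-\frac1{8c_k}=\frac1{8c_k}
\]
plus an arbitrarily small amount. So (i) is preserved as well.

If $X'=X$, we contract the edge $X*_{X'}D$. In all cases we then contract degenerate edges until none is left. The result is $\cT_{k+1}$.

We impose two further conditions on each subgroup $N$ used in step $k$. It lies in the image of the subgroup used for the preceding fold, and it contains no non-trivial element of word length at most $k$. Both conditions hold for all deep $N$.

Each step removes an edge with a group of smallest order and creates only edges with larger groups. Hence
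\begin{equation}\label{eq:growth}
c_k\longrightarrow\infty .
\end{equation}
Let $G$ be the direct limit of the epimorphisms $G_0\to G_1\to\cdots$. Every ball in $\Cay(G,S)$ coincides with the corresponding ball in $\Cay(G_k,S)$ for all large $k$. The vertex groups of each $\cT_k$ embed in $G$ and generate it. In particular, $G$ is infinite by \eqref{eq:growth}.

The first condition on the subgroups $N$ shows that each of the corresponding finite quotients is a quotient of $G$. By the second condition, these quotients separate the elements of $G$. So $G$ is residually finite.

\medskip
\noindent\emph{One end.}
Suppose that $G$ has more than one end. By Stallings' theorem \cite{Stallings}, it acts on a tree without inversions and without a global fixed point, in such a way that all edge stabilizers have the same finite order $c$. Choose $k$ with $c_k>c$. Every vertex group of $\cT_k$ is finite, so it fixes a vertex. Every edge group of $\cT_k$ fixes no edge, so it fixes exactly one vertex. It follows that adjacent vertex groups fix the same vertex. Hence all vertex groups have a common fixed vertex. They generate $G$, which is a contradiction.

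\medskip
\noindent\emph{The uniqueness threshold.}
Let $p<1$ and let $j$ be such that $p\le1-1/j$. The probability that $1$ and $g_j$ are connected inside a given ball of $\Cay(G,S)$ equals the corresponding probability for $G_k$ when $k$ is large. By (ii) it is less than $1/j$. Letting the radius tend to infinity gives $\tau^G_p(1,g_j)\le1/j$. Thus $\inf_g\tau^G_p(1,g)=0$ for every $p<1$. Now \eqref{eq:criterion} and Remark \ref{rem:generators} prove (a).

\medskip
\noindent\emph{The Euler characteristics.}
The numbers $-\chi(G_k)$ decrease to a limit $\beta'\ge\beta$. We show that $\beta'=\beta$. Assume that $\beta'>\beta$. Since $-\chi(H_k)\ge\beta'$, it follows from \eqref{eq:growth} that the inequality in \eqref{eq:second} holds for all large $k$.

Let $E_k$ be the sum of the reciprocals of the orders of the edge groups of $\cT_k$. The first fold in a step does not change this sum. The second fold lowers it by $1/(8c_k)$. If $X'=X$, then the contraction lowers it by $1/(2c_k)$. Further contractions do not increase it. Moreover, $\cT_k$ has at most $d+2k$ edges, so $E_k\le(d+2k)/c_k$. For all large $k$ we conclude that
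\[
E_{k+1}\le E_k-\frac1{8c_k}\le\Bigl(1-\frac1{8(d+2k)}\Bigr)E_k .
\]
The harmonic series diverges, so $E_k\to0$. But $E_k\ge-\chi(G_k)\ge\beta'>0$, a contradiction.

\medskip
\noindent\emph{The first $\ell^2$-Betti number and the cost.}
For an infinite group with finite generating family $S$, Pichot's formula (\cite[Proposition~2]{Pichot}, in the form used in \cite{FK}) reads
\[
b_1^{(2)}=|S|-1-\sum_{s\in S}\ \sup_z\frac{|\langle z,(1,s)\rangle|^2}{\langle z,z\rangle},
\]
where $z$ ranges over the non-zero finite cycles of the Cayley graph. Each finite cycle of $\Cay(G,S)$ is also a cycle of $\Cay(G_k,S)$ for all large $k$. Therefore
\[
b_1^{(2)}(G)\ge\lim_{k\to\infty}b_1^{(2)}(G_k)=\beta .
\]

Consider an essentially free probability measure preserving action of $G$. Fix $k$, denote the vertex and edge groups of $\cT_k$ by $G_v$ and $G_e$, and choose a root $v_0$ of $\cT_k$. The orbits of $G_{v_0}$ are generated by a graphing of cost $1-1/|G_{v_0}|$. Let $v$ be another vertex, and let $e$ be the edge from $v$ towards the root. In each $G_v$-orbit, join the $[G_v:G_e]$ orbits of $G_e$ by the edges of a tree. This can be done measurably and has cost $1/|G_e|-1/|G_v|$.

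By induction on the distance from the root, the union of these graphings connects the orbits of every vertex group. Hence it generates the orbit relation of $G$. Its cost is $1-\chi(G_k)$. Letting $k\to\infty$ shows that the action has cost at most $1+\beta$. By Gaboriau's inequality \cite[Corollaire~3.23]{Gab02}, its cost is at least $1+b_1^{(2)}(G)\ge1+\beta$. This proves (b).
\end{proof}

\begin{remark}
\begin{enumerate}
\item By \cite{BB}, none of the groups in Theorem \ref{thm:main} is finitely presented. By \cite{DGRSY}, none of them is amenable, even when $\beta=0$.
\item The construction relies on finite subgroups of unbounded order. We do not know whether there is a finitely generated torsion-free one-ended group with $p_u=1$.
\item The proof of Theorem \ref{thm:prime} uses that the exponent is prime. We do not know whether every infinite finitely generated torsion group satisfies $p_u<1$.
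\end{enumerate}
\end{remark}

\end{document}
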